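\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\def\epsilon{\varepsilon}
\newcommand{\kk}{\underline{k}}
\newcommand{\PO}{\mathbb{P}\Omega(\underline{k})}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\PP}{\mathbf{P}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\title{The Limit Shape of Random Convex Flat Cone Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper determines the shape of a random convex polyhedron with many vertices, drawn from Thurston's complex hyperbolic volume on the moduli space of flat cone spheres. If the $n$ curvatures are comparable to one another, the surface of area one converges to the round sphere, and any fixed deviation has probability exponentially small in $n$. For equal curvatures we prove a full large deviation principle, whose rate function is Hamilton's entropy. As an application, we find the limit laws of the distance between two given singularities and of the distance between the closest two.
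\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Random flat cone spheres}
A \emph{flat cone sphere} is a sphere whose metric is Euclidean away from finitely many conical singularities $x_1,\ldots,x_n$. A singularity of angle $2\pi(1-k_i)$ has \emph{curvature} $k_i$, and the curvatures add up to $2$. The sphere is \emph{convex} if every $k_i$ is positive. By Alexandrov's theorem~\cite{Al}, the convex flat cone spheres are the surfaces of convex polyhedra, doubled polygons included.

Fix $\kk=(k_1,\ldots,k_n)\in(0,1)^n$ with sum $2$. Let $\PO$ be the moduli space of labeled spheres with these curvatures, up to homothety. It carries a complex hyperbolic metric of finite volume, constructed by Deligne and Mostow~\cite{DM} and by Thurston~\cite{Th}. Normalizing the volume gives a probability measure $\PP_{\kk}$. We represent each class by its member $X$ of area one.

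The total volume was computed by McMullen~\cite{Mc} and by Koziarz and Nguyen~\cite{KN}. Rukhovich~\cite{Ru} points out that, beyond this, little is known about the behavior of a random flat cone sphere, and he finds a recursion for the law of the distance between two singularities. Fu decomposes $\PO$ into thick and thin parts to estimate lengths of trajectories~\cite{Fu24}, and then studies the average number of saddle connections~\cite{Fu25}. These results concern a fixed curvature vector.

For other models of random spheres the limit of large size is understood. Uniform planar quadrangulations converge to the Brownian sphere~\cite{LG,Mi}, and so do hyperbolic spheres with many cusps~\cite{BC}. This paper solves the corresponding problem for Thurston's measure, where the limit turns out to be deterministic and smooth. We know of no earlier result or printed conjecture on this limit.

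Let $\cA$ be the space of convex surfaces of area one, doubled planar domains included, taken up to isometry and equipped with the Gromov--Hausdorff distance $d_{GH}$. Let $\mathbb S\in\cA$ be the round sphere. For $\Lambda\ge1$, we call $\kk$ \emph{$\Lambda$-comparable} if
\[
\frac{2}{\Lambda n}\le k_i\le\frac{2\Lambda}{n}\qquad\text{for all } i .
\]
The case $\Lambda=1$ is that of equal curvatures.

\begin{thm}\label{thm:round}
For every $\Lambda\ge1$ and $\epsilon>0$ there is $c>0$ such that, for all large $n$ and every $\Lambda$-comparable $\kk$ with $n$ entries,
\[
\PP_{\kk}\big(d_{GH}(X,\mathbb S)\ge\epsilon\big)\le e^{-cn}.
\]
\end{thm}

\begin{remark}
The polyhedron realizing $X$ is then also close to a round ball in the Hausdorff distance, with the same kind of probability bound. Indeed, suppose convex surfaces converge to $\mathbb S$ in $\cA$. After translations, a subsequence of the bodies converges. The limit body has boundary isometric to $\mathbb S$~\cite{Al}, so it is a ball by Pogorelov's uniqueness theorem~\cite{Po}.
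\end{remark}

The second main result gives the probability of every other shape. The relative entropy of two probability measures is $H(\nu|a)=\int\log\frac{d\nu}{da}\,d\nu$ if $\nu\ll a$, and $+\infty$ otherwise. For $Y\in\cA$ with curvature measure $\omega_Y$ and area measure $a_Y$, set
\[
\cH(Y)=H\Big(\frac{\omega_Y}{4\pi}\,\Big|\,a_Y\Big).
\]
If $Y$ is smooth with Gaussian curvature $K$, then $\cH(Y)=\frac1{4\pi}\int K\log\frac K{4\pi}\,da_Y$. Up to normalization, this is the entropy that Hamilton introduced to study the Ricci flow on the sphere~\cite{Ha}.

\begin{thm}\label{thm:ldp}
For each $n$ let $\kk^{(n)}$ be a $\Lambda$-comparable vector with $n$ entries, and write $\PP_n=\PP_{\kk^{(n)}}$. For every open set $O\subset\cA$ and every closed set $F\subset\cA$,
\[
\liminf_{n\to\infty}\frac1n\log\PP_n(X\in O)\ge-\inf_O\cH,
\qquad
\limsup_{n\to\infty}\frac1n\log\PP_n(X\in F)\le-\frac1\Lambda\inf_F\cH .
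\]
The sublevel sets of $\cH$ are compact, and $\mathbb S$ is its only zero. In particular, for equal curvatures, $X$ satisfies a large deviation principle with speed $n$ and good rate function $\cH$.
\end{thm}

\begin{remark}
Roundness is not forced by the curvatures. By the lower bound, every smooth convex surface is approximated with probability at least $e^{-Cn}$. So the exponential order in Theorem~\ref{thm:round} is sharp. We do not know whether comparability can be weakened to $\max_ik_i\to0$.
\end{remark}

\subsection{Applications to distances between singularities}
For equal curvatures and large $n$, we can answer the question in the title of~\cite{Ru}: how close are the singularities of a random flat cone sphere? Write $d_X$ for the distance on $X$.

\begin{thm}\label{thm:dist}
Let $\kk=(2/n,\ldots,2/n)$ and let $n\to\infty$.
\begin{enumerate}
\item For $0\le s\le\sqrt\pi/2$, we have $\PP_{\kk}\big(d_X(x_1,x_2)\le s\big)\to\sin^2(\sqrt\pi\,s)$.
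\item For $t>0$, the number of pairs of singularities at distance at most $t/n$ converges in law to a Poisson variable of mean $\pi t^2/2$. In particular,
\[
\PP_{\kk}\Big(\min_{i\ne j}d_X(x_i,x_j)>\frac tn\Big)\longrightarrow e^{-\pi t^2/2}.
\]
\end{enumerate}
\end{thm}

The second statement is an analogue of the theorem of Mirzakhani and Petri~\cite{MP} on short geodesics of random hyperbolic surfaces.

\subsection{Proof strategy}
The organizing idea comes from~\cite{Fu24}. There, degeneration in $\PO$ is detected by forests of short saddle connections, short loops are shown to bound small domains, and the thick and thin parts are treated separately. The constants in~\cite{Fu24} depend on $n$ and on the curvature gap $\min_I|1-\sum_{i\in I}k_i|$. For us this gap is at most $\Lambda/n$ and may vanish, so those estimates do not apply.

We use forests whose number of edges is proportional to $n$ and whose edges are much shorter than $n^{-1/2}$ on average. We show that every degeneration, metric or conformal, produces such a forest. The spheres carrying one have volume at most $e^{-Ln}$, with $L$ as large as we wish. Bounding volumes by counting triangulations in period coordinates goes back to Masur and Smillie~\cite{MS}. Here the dependence on $n$ has to be tracked.

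On the thick part we write Thurston's volume in conformal coordinates. The formula is classical in substance (see~\cite{Ve,Va}). It says, roughly, that each singularity is distributed according to the area of the surface that all of them define. A surface whose curvature differs from its area therefore pays the relative entropy of the two.

To make this precise we use truncation and change of measure, as in the theory of mean field point vortices~\cite{CLMP,Ki,BG} and in Berman's probabilistic approach to K\"ahler--Einstein metrics~\cite{Be}. In our density the pair attraction is twice the threshold for total collapse, and the measure is invariant under a noncompact group. This is why the thin parts need a geometric argument.

\subsection{Organization}
Section~\ref{sec:moduli} describes convex surfaces and Thurston's volume conformally. Section~\ref{sec:thin} bounds the volume of the thin parts, and Section~\ref{sec:thick} treats the thick part. Section~\ref{sec:proof} proves the three theorems and ends with examples.

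Throughout, $\kk$ is $\Lambda$-comparable and $n$ is large in terms of the parameters that have been fixed. Constants $C$ depend only on $\Lambda$, unless a further dependence is displayed.

\section{Convex Surfaces and Moduli Spaces}\label{sec:moduli}

\subsection{Conformal description}
Identify the unit sphere $S^2\subset\mathbb R^3$ with $\mathbb C\cup\{\infty\}$. Let $g_0$ be its round metric scaled to area one, with area measure $\sigma$ and distance $d_0$. Put $\|x-y\|=\frac12|x-y|$, and let $B(p,r)$ be the open ball for this distance. Thus $\sigma(B(p,r))=r^2$ for $r\le1$. Let $\mathcal P$ be the compact space of probability measures on $S^2$ with the weak topology. For $\nu\in\mathcal P$ define
\[
G(x,y)=-\log\|x-y\|^2\ge0,\qquad \phi_\nu=2\int G(\cdot,y)\,d\nu(y),\qquad A(\nu)=\int e^{\phi_\nu}d\sigma\ge1 .
\]
When $A(\nu)$ is finite, put $a_\nu=e^{\phi_\nu}\sigma/A(\nu)$. Note that $\phi_\sigma\equiv2$.

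\begin{thm}[Reshetnyak; see~{\cite[\S7]{Re}} and~\cite{Tr}]\label{thm:resh}
Suppose that every atom of $\nu\in\mathcal P$ has mass less than $\frac12$. Then the length metric of $A(\nu)^{-1}e^{\phi_\nu}g_0$ defines a surface $Y_\nu\in\cA$, with area measure $a_\nu$ and curvature measure $4\pi\nu$. Every element of $\cA$ arises in this way. If $\nu_j\to\nu$, the length metrics of $e^{\phi_{\nu_j}}g_0$ converge uniformly to that of $e^{\phi_\nu}g_0$.
\end{thm}

We write $J(\nu)=H(\nu|a_\nu)=\cH(Y_\nu)$. A configuration $x=(x_1,\ldots,x_n)$ of distinct points defines the measure $\nu_x=\frac12\sum k_i\delta_{x_i}$, and $Y_{\nu_x}$ is a flat cone sphere with curvatures $\kk$. This identifies $\PO$ with the space of configurations modulo M\"obius transformations. The class of $x$ is denoted by $[x]$.

Let $\phi_{\nu,M}$ be defined like $\phi_\nu$, with $\min(G,M)$ in place of $G$. The map $\nu\mapsto\phi_{\nu,M}$ is continuous into $C(S^2)$, and
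\begin{equation}\label{eq:trunc}
\|\phi_\nu-\phi_{\nu,M}\|_{L^1(\sigma)}=2e^{-M}.
\end{equation}

\subsection{Thick parts}
\begin{definition}
Let $\cS(\theta,r)$ be the compact set of $\nu\in\mathcal P$ such that $\nu(B(p,r))\le\theta$ for all $p$. The \emph{thick part} $\cT(\theta,r)\subset\PO$ consists of the classes that have a representative $x$ with $\nu_x\in\cS(\theta,r)$.
\end{definition}

\begin{lemma}\label{lem:spread}
\begin{enumerate}
\item If all atoms of $\nu$ have mass less than $\theta$, then a neighborhood of $\nu$ lies in $\cS(\theta,r)$ for some $r>0$.
\item If $p\ge1$ and $4p\theta\le1$, then $\int e^{p\phi_\nu}d\sigma\le C(p,r)$ for $\nu\in\cS(\theta,r)$.
\item On $\cS(\frac18,r)$, the maps $\nu\mapsto e^{\phi_\nu}\in L^1(\sigma)$ and $\nu\mapsto Y_\nu$ are continuous, and $J$ is lower semicontinuous.
\item The M\"obius maps that send some element of $\cS(\frac18,r)$ into $\cS(\frac18,r)$ form a relatively compact set.
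\end{enumerate}
\end{lemma}

\begin{proof}
(1) By compactness, there is $r$ such that all closed balls of radius $2r$ have mass less than $\theta$. For centers in a finite $r$-net, this persists on a neighborhood of $\nu$.

(2) Let $B=B(z,r)$. For $y\in B(z,r/2)$ we have $\phi_\nu(y)\le2\int_BG(y,\cdot)\,d\nu+C(r)$. Since $2p\,\nu(B)\le\frac12$, Jensen's inequality bounds $e^{p\phi_\nu(y)}$ by $C(p,r)$ times an average of the functions $e^{G(y,z')/2}$. Each of these has integral $2$ in $y$. Now cover $S^2$ by finitely many balls $B(z,r/2)$.

(3) By~\eqref{eq:trunc}, $\nu\mapsto\phi_\nu$ is continuous into $L^1$. By (2), $e^{\phi_\nu}$ is bounded in $L^2$. So $e^{\phi_\nu}$ varies continuously in $L^1$. The rest follows from Theorem~\ref{thm:resh} and the joint lower semicontinuity of relative entropy.

(4) A M\"obius map outside a large compact set sends the complement of some ball of radius $r$ into a ball of radius $r$. The image measure then gives that ball mass at least $\frac78$.
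\end{proof}

\subsection{Thurston's volume}\label{sec:volume}
Normalize $(x_1,x_2,x_n)=(0,1,\infty)$, and write $u_i$ for the position of $x_i$. The flat metrics with these singularities are $|c\,\omega_u|^2$, where $c\in\mathbb C^*$ and
\[
\omega_u=\prod_{i<n}(\zeta-u_i)^{-k_i}\,d\zeta .
\]
Take an embedded tree with vertices $x_1,\ldots,x_{n-1}$, and a branch of $\omega_u$ along each edge $e$. The periods $Z_e=c\int_e\omega_u$ are local coordinates in $\mathbb C^{n-2}$. In them the area is a Hermitian form, which defines the complex hyperbolic metric~\cite{Th}.

For $E\subset\PO$, let $\vol(E)$ be the Lebesgue measure, in these coordinates, of the set of $(c,u)$ with class in $E$ and area at most one. The proof below shows that it does not depend on the tree. It is locally invariant under the unitary group of the area form, so it is a constant multiple of Thurston's volume.

Define
\begin{equation}\label{eq:f}
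f(x)=A(\nu_x)^{2-n}\exp\Big(\sum_{i<j}(k_i+k_j)\,G(x_i,x_j)\Big).
\end{equation}
Let $\mu$ be the measure $f(0,1,u_3,\ldots,u_{n-1},\infty)\,d\sigma(u_3)\cdots d\sigma(u_{n-1})$ on $\PO$.

\begin{prop}\label{prop:density}
We have
\[
\vol=\frac{\gamma^2}{4(n-2)}\,\mu,\qquad\text{where}\quad\gamma=\frac{\prod_{i<n}\Gamma(1-k_i)}{\Gamma(k_n)} .
\]
In particular $\PP_{\kk}=\mu/\mu(\PO)$ and $\mu\le\Lambda^2n^3\vol$.
\end{prop}

\begin{proof}
We use Varchenko's determinant formula~\cite{Va}. For real $t_1<\dots<t_m$ and $\alpha_l>0$,
\[
\left|\det\left(\int_{t_i}^{t_{i+1}}\frac{\alpha_j}{t-t_j}\prod_l|t-t_l|^{\alpha_l}\,dt\right)_{\substack{1\le i<m\\1<j\le m}}\right|
=\frac{\prod_l\Gamma(1+\alpha_l)}{\Gamma(1+\sum_l\alpha_l)}\prod_{i<j}(t_j-t_i)^{\alpha_i+\alpha_j}.
\]
Up to sign, the determinant is the Jacobian of the integrals $\int_{t_i}^{t_{i+1}}\prod_l|t-t_l|^{\alpha_l}dt$ with respect to $t_2,\ldots,t_m$. In that form the identity continues analytically to $\alpha_l>-1$, and to complex points joined by any embedded path.

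Any embedded tree can be turned into a path by sliding edges along adjacent edges. A slide replaces $Z_e$ by $\xi Z_e+\xi'Z_{e'}$ with $|\xi|=|\xi'|=1$, so it preserves Lebesgue measure. Hence, for every tree, the periods of $\omega_z$ with $z_1=0$ satisfy
\[
\left|\frac{\partial(Z_e)}{\partial(z_2,\ldots,z_{n-1})}\right|=(1-k_n)\,\gamma\prod_{i<j<n}|z_i-z_j|^{-k_i-k_j}.
\]
Substituting $z=\tau u$ multiplies the periods by $c=\tau^{k_n-1}$. In the variables $(c,u)$, Lebesgue measure therefore becomes
\[
\gamma^2|c|^{2(n-3)}\Pi(u)\,d^2c\prod_{i=3}^{n-1}d^2u_i,\qquad \Pi(u)=\prod_{i<j<n}|u_i-u_j|^{-2(k_i+k_j)} .
\]
Let $A_0$ be the area of $|\omega_u|^2$. Integrating over $|c|^2A_0\le1$ gives
\[
\vol=\frac{\pi\gamma^2}{n-2}\,A_0^{2-n}\,\Pi(u)\prod_{i=3}^{n-1}d^2u_i .
\]
Put $h(z)=1+|z|^2$. Then $\sigma=d^2z/(\pi h^2)$, $\|z-w\|^2=|z-w|^2/(h(z)h(w))$ and $\|z-\infty\|^2=1/h(z)$. It follows that
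\[
A(\nu_x)=\frac{A_0}{\pi}\prod_{i<n}h(u_i)^{k_i},\qquad f=\pi^{n-2}A_0^{2-n}\,\Pi(u)\prod_{i<n}h(u_i)^2 .
\]
Since $h(0)h(1)=2$, this proves the formula. The last claim holds because $\gamma\ge k_n\ge2/(\Lambda n)$.
\end{proof}

Let $g$ be a M\"obius map with Jacobian $\lambda_g$ relative to $\sigma$. Then $\|gx-gy\|^4=\lambda_g(x)\lambda_g(y)\|x-y\|^4$, and this gives $f(gx)=f(x)\prod_i\lambda_g(x_i)^{-1}$. So $f\sigma^n$ is M\"obius invariant. In the coordinates $x=g\cdot(0,1,u,\infty)$ it is the product of $\mu$ and a Haar measure $m$ that does not depend on $\kk$ or $n$. Thus, for Borel sets $E\subset\PO$ and $W\subset(S^2)^n$,
\begin{equation}\label{eq:fubini}
\int_{\{x\in W,\ [x]\in E\}}f\,d\sigma^n=\int_Em\{g:gx\in W\}\,d\mu([x]).
\end{equation}
For $U\subset\mathcal P$, put
\[
I_n(U)=\int_{\{\nu_x\in U\}}f\,d\sigma^n .
\]

\begin{lemma}\label{lem:gauge}
Let $E\subset\PO$ and $U\subset\mathcal P$ be Borel sets.
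\begin{enumerate}
\item If $\nu_x\in U$ whenever $[x]\in E$, then $\mu(E\cap\cT(\theta,r))\le C\,I_n(U\cap\cS(\theta,r/2))$.
\item If $U\subset\cS(\frac18,r)$, and $[x]\in E$ whenever $\nu_x\in U$, then $I_n(U)\le C(r)\,\mu(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $2$-bi-Lipschitz M\"obius maps have positive Haar measure and send $\cS(\theta,r)$ into $\cS(\theta,r/2)$. So (1) follows from~\eqref{eq:fubini}. Part (2) follows from~\eqref{eq:fubini} and Lemma~\ref{lem:spread}(4).
\end{proof}

\section{Thin Parts of the Moduli Space}\label{sec:thin}

The goal of this section is the following estimate.

\begin{thm}\label{thm:thin}
For every $\theta\in(0,\frac18]$ and $L>0$ there is $r>0$ such that, for all large $n$,
\[
\mu\big(\PO\setminus\cT(\theta,r)\big)\le e^{-Ln}.
\]
\end{thm}

We use some standard facts about a convex flat cone sphere $X$. Shortest paths do not pass through singularities. The complement of the cut locus of a point $y$ is the injective, locally isometric image of a star-shaped subset of the tangent cone at $y$. In particular, if $B_X(y,t)$ is the metric ball, then $t^{-2}\mathrm{Area}\,B_X(y,t)$ is nonincreasing in $t$.

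\subsection{Short forests}
In this section, a \emph{forest} has its vertices among $x_1,\ldots,x_{n-1}$, and its edges are shortest paths, which may cross. Its length is the sum of the lengths of its edges.

\begin{lemma}\label{lem:tree}
Any $j$ points in a closed ball of radius $\rho$ in $X$ are joined by a tree of shortest paths of length at most $12\rho\sqrt j$.
\end{lemma}

\begin{proof}
Order the points so that each is as far as possible from its predecessors, and join each to its nearest predecessor. Let $t_i\le2\rho$ be the length of the edge added with the $i$-th point. The first $i$ points are pairwise at distance at least $t_i$. So the open balls of radius $t_i/2$ around them are disjoint, and they lie in $B_X(p,2\rho)$, where $p$ is the given center. By area monotonicity, each occupies a fraction at least $(t_i/6\rho)^2$ of that ball. Hence $t_i\le6\rho/\sqrt i$, and we sum over $i$.
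\end{proof}

\begin{definition}
The \emph{thin part} $V(d,\rho,D)$ is the set of $X\in\PO$ of diameter at most $D$ that carry a forest with $d$ edges and length at most $\rho\sqrt n$.
\end{definition}

This is a variant of the sets $U_{d,\epsilon}$ of~\cite{Fu24}, with a bound on the total length in place of a bound on each edge.

\begin{prop}\label{prop:forest}
For $1\le d\le n-2$ we have $\mu(V(d,\rho,D))\le C^n\rho^{2d}D^{2(n-2-d)}$.
\end{prop}

\begin{proof}
Put $N=n-2$. Given $X\in V(d,\rho,D)$, let $T$ be a spanning tree of $x_1,\ldots,x_{n-1}$ of minimal length. By Lemma~\ref{lem:tree}, its length is at most $12D\sqrt n$. By the greedy construction of minimal spanning trees, its $d$ shortest edges form a shortest forest with $d$ edges. Their total length is thus at most $\rho\sqrt n$.

The tree $T$ is embedded. Two of its edges with a common endpoint cannot meet again, since they are shortest paths. Suppose that edges $ab$ and $a'b'$ with distinct endpoints cross. Removing them leaves three components, and we may assume that $b$ and $a'$ lie in the middle one. Then $aa'$ and $bb'$ reconnect the tree and have smaller total length, a contradiction.

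The complement of $T$ is a disk containing $x_n$. Join $x_n$ to a corner of this disk by a segment $e_0$, and triangulate the resulting flat polygon by diagonals. The \emph{type} of $X$ records this labeled triangulation, the tree $T$, the edge $e_0$ and the $d$ shortest edges of $T$. Planar maps with $3n-6$ edges number at most $C^n$~\cite{Tu}, so there are at most $C^nn!$ types.

For a fixed type, the periods $(Z_e)_{e\in T}$ determine the surface. Indeed, each cut edge appears twice on the boundary of the polygon, and the two vectors differ by a rotation that depends only on the type and $\kk$. The two copies of $e_0$ differ by a nontrivial rotation, so the vector of $e_0$ is determined by the condition that the polygon closes. The diagonals are sums of sides, so all triangles are determined.

It remains to measure the set of possible periods. Scaling down to area at most one preserves the two length bounds above. The set $\{Z\in\mathbb C^j:\sum|Z_e|\le R\}$ has measure $(2\pi R^2)^j/(2j)!$. Therefore
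\[
\vol(V(d,\rho,D))\le C^nn!\cdot\frac{(2\pi\rho^2n)^d}{(2d)!}\cdot\frac{(288\pi D^2n)^{N-d}}{(2N-2d)!}.
\]
Finally, $(2d)!\,(2N-2d)!\ge4^{-N}(2N)!\ge(N/e)^{2N}$. So the factors $n!$ and $n^N$ cancel against the denominator up to $C^n$. We conclude with Proposition~\ref{prop:density}.
\end{proof}

\subsection{Long spheres}
\begin{lemma}\label{lem:tips}
If $X$ has diameter $D$ and $0<\epsilon<1$, then two balls of radius $C/(\epsilon D)$ contain a fraction at least $1-\epsilon$ of the curvature.
\end{lemma}

\begin{proof}
Realize $X$ as the boundary of a convex polyhedron, possibly flat. Let $p,q$ be the endpoints of an extrinsic diameter, of length $D'$, and let $e=(q-p)/D'$. Plane sections show that $D\le\pi D'/2$. The polyhedron contains the triangle $pqy$ for each of its points $y$. Since its surface area is one, it lies within distance $h=1/D'$ of the line $pq$.

Suppose that a vertex $y$ has a unit outer normal $v$ with $v\cdot e\ge\epsilon$, and put $s=(q-y)\cdot e\ge0$. The inequality $v\cdot(y-q)\ge0$ gives $\epsilon s\le h$. In a plane through $p,q,y$, the boundary arc from $q$ to $y$ is a convex arc in a rectangle of sides $s$ and $h$. Hence $d_X(q,y)\le s+2h\le3h/\epsilon$. The same holds at $p$ when $v\cdot e\le-\epsilon$.

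The curvature of a vertex is proportional to the measure of its set of outer normals. The unit vectors with $|v\cdot e|\ge\epsilon$ form a fraction $1-\epsilon$ of the sphere, which proves the lemma.
\end{proof}

\begin{prop}\label{prop:diam}
For $D\ge1$ we have $\mu(\diam X\ge D)\le(C/D)^n$.
\end{prop}

\begin{proof}
Suppose that $D\le\diam X\le2D$, and apply Lemma~\ref{lem:tips} with $\epsilon=1/(10\Lambda)$. By the lower bound on the $k_i$, at least $9n/10$ singularities lie in two balls of radius $C/D$. Lemma~\ref{lem:tree} gives $X\in V(d,C/D,2D)$ with $d=\lceil4n/5\rceil$. By Proposition~\ref{prop:forest}, these surfaces have measure at most $C^nD^{2n-4d}\le(C/D)^n$. Now sum over the intervals $[2^jD,2^{j+1}D]$.
\end{proof}

\subsection{Conformal degeneration}
The next lemma shows that a short loop bounds a small domain. The diameter plays the role that the curvature gap plays in~\cite{Fu24}.

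\begin{lemma}\label{lem:loop}
Let $X$ have diameter at most $D$, and let $\Gamma\subset X$ be a Jordan curve of length $\ell$. Then one side of $\Gamma$ lies in a closed ball of radius $(D^2+1)\ell$.
\end{lemma}

\begin{proof}
Suppose that each side contains a point at distance at least $\rho>0$ from $\Gamma$, and let $y$ be one of these points. In the star-shaped domain at $y$, the preimage of $\Gamma$ has length at most $\ell$ and stays at distance at least $\rho$ from the origin. So the directions that meet it have measure at most $\ell/\rho$.

Almost every point on the other side of $\Gamma$ is reached in one of these directions, within distance $D$. That side therefore has area at most $D^2\ell/(2\rho)$. Adding the bounds for the two sides gives $\rho\le D^2\ell$. Hence one side lies within distance $D^2\ell$ of $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
By Proposition~\ref{prop:diam}, choose $D\ge1$ with $\mu(\diam X\ge D)\le e^{-(L+1)n}$. Let $r<\frac14$, and let $X\notin\cT(\theta,r)$ have diameter at most $D$.

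All atoms of $\nu_x$ have mass less than $\frac12$. So $X$ has a representative $x$ whose measure $\nu_x$ has barycenter $0$ in $\mathbb R^3$~\cite{DE}. Since $X\notin\cT(\theta,r)$, some ball $B(p,r)$ has mass greater than $\theta$. The complement of $B(p,\frac12)$ is $\{y:y\cdot p\le\frac12\}$. By the barycenter condition, it has mass at least $\frac13$.

Let $\ell(t)$ be the length in $X$ of the circle $\partial B(p,t)$. Since $X$ has area one, the Cauchy--Schwarz inequality gives $\int_r^{1/2}\ell(t)^2\,dt/t\le C$. So some such circle avoids the singularities and has length at most $C/\sqrt{\log(1/2r)}$. Each of its sides contains at least $\theta n/\Lambda$ singularities. Lemmas~\ref{lem:loop} and~\ref{lem:tree} now show that $X\in V(d,\rho,D)$, where
\[
d=\Big\lfloor\frac{\theta n}{2\Lambda}\Big\rfloor,\qquad\rho=\frac{CD^2}{\sqrt{\log(1/2r)}} .
\]
By Proposition~\ref{prop:forest}, this set has measure at most $C^nD^{2n}\rho^{2d}$. For $r$ small enough, this is at most $e^{-(L+1)n}$.
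\end{proof}

\section{Estimates in the Thick Part}\label{sec:thick}

Put $R_M(x)=\sum_{i<j}(k_i+k_j)\,(G(x_i,x_j)-M)_+$. The exponent in~\eqref{eq:f} splits as
\begin{equation}\label{eq:split}
\sum_{i<j}(k_i+k_j)\,G(x_i,x_j)=\sum_i\phi_{\nu_x,M}(x_i)-2M+R_M(x).
\end{equation}

\subsection{Close pairs}
We first show that $R_M$ is negligible in the thick part.

\begin{lemma}\label{lem:close}
Let $q\ge1$, $\theta=1/(16q\Lambda^2)$ and $\nu_0\in\cS(\theta,r)$. Let $b_M$ be the probability measure proportional to $e^{\phi_{\nu_0,M}}\sigma$. Given $\epsilon>0$, for all large $M$ and all $n$,
\[
\int_{\{\nu_x\in\cS(\theta,r)\}}e^{qR_M}\,db_M^n\le e^{\epsilon n}.
\]
\end{lemma}

\begin{proof}
Partition $S^2$ into finitely many cells of positive measure and diameter less than $r/3$. Assume that $e^{-M/2}\le r/3$. Condition on the cell containing each $x_i$. The points remain independent, and we need only consider assignments realized by some $x$ with $\nu_x\in\cS(\theta,r)$.

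Join two indices $i\ne j$ if their cells are at distance less than $r/3$. Only joined pairs contribute to $R_M$. The neighbors of $i$ lie in $B(x_i,r)$, so this graph has degree less than $\Lambda\theta n$. By greedy coloring, its edges split into $\chi\le2\Lambda\theta n$ matchings.

Apply H\"older's inequality with one factor for each matching. Within a matching the terms are independent, and there are at most $n/2$ of them. Moreover $\chi q(k_i+k_j)\le8q\Lambda^2\theta=\frac12$. So the conditional expectation of $e^{qR_M}$ is at most
\[
\Big(\max_{i\ne j}\mathbf E\,e^{(G(x_i,x_j)-M)_+/2}\Big)^{n/2}.
\]
We have $0\le\phi_{\nu_0,M}\le2\theta M+C(r)$. Hence the conditional law of $x_j$ has density at most $C(r)e^{2\theta M}$ with respect to $\sigma$. Also $\int(e^{(G(y,\cdot)-M)_+/2}-1)\,d\sigma=e^{-M}$ for every $y$. The maximum above is therefore at most $1+C(r)e^{-(1-2\theta)M}$, which tends to $1$ as $M\to\infty$.
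\end{proof}

\subsection{Local upper and lower bounds}
Put $\theta_0=1/(64\Lambda^2)$.

\begin{prop}\label{prop:upper}
Suppose that all atoms of $\nu_0$ have mass at most $\theta_0$, and let $t<J(\nu_0)/\Lambda$. Then $\nu_0$ has a neighborhood $U$ such that $I_n(U)\le e^{-tn}$ for all large $n$.
\end{prop}

\begin{proof}
Recall that $J(\nu_0)$ is the supremum of $\int g\,d\nu_0$ over continuous functions $g$ with $\int e^g\,da_{\nu_0}=1$~\cite[\S6.2]{DZ}. So we can choose such a $g$, an exponent $p>1$ and $\epsilon>0$ with
\[
\int g\,d\nu_0=p\Lambda(t+6\epsilon).
\]
If $\nu_0$ has an atom, then $J(\nu_0)=\infty$ and we take $p=2$. Let $q$ be the conjugate exponent and $\theta=1/(16q\Lambda^2)$. In both cases the atoms of $\nu_0$ have mass less than $\theta$. By Lemma~\ref{lem:spread}(1), some neighborhood $U$ of $\nu_0$ lies in some $\cS(\theta,r)$.

Choose $M$ so large that Lemma~\ref{lem:close} holds and $\int e^g\,db_M\le e^\epsilon$. Shrink $U$ so that, for all $\nu\in U$,
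\[
\sup|\phi_{\nu,M}-\phi_{\nu_0,M}|\le\epsilon,\qquad\int g\,d\nu\ge\int g\,d\nu_0-\epsilon .
\]
For $\nu_x\in U$ we have $A(\nu_x)\ge e^{-\epsilon}\int e^{\phi_{\nu_0,M}}d\sigma$. Together with~\eqref{eq:split}, this gives
\begin{equation}\label{eq:compare}
f\sigma^n\le A(\nu_0)^2\,e^{2\epsilon n}\,e^{R_M}\,b_M^n\qquad\text{on }\{\nu_x\in U\}.
\end{equation}
The numbers $\tau_i=nk_i/(2\Lambda)$ lie in $(0,1]$ and have sum $n/\Lambda$. By Jensen's inequality, $\int e^{\tau_ig}\,db_M\le e^{\tau_i\epsilon}$. Since $\sum_i\tau_ig(x_i)=\frac n\Lambda\int g\,d\nu_x$, Markov's inequality gives
\[
b_M^n(\nu_x\in U)\le\exp\Big(-\frac n\Lambda\Big(\int g\,d\nu_0-2\epsilon\Big)\Big)\le e^{-p(t+4\epsilon)n}.
\]
Integrating~\eqref{eq:compare} and using H\"older's inequality and Lemma~\ref{lem:close}, we obtain
\[
I_n(U)\le A(\nu_0)^2\,e^{2\epsilon n}\,e^{\epsilon n/q}\,e^{-(t+4\epsilon)n}.
\]
This is at most $e^{-tn}$ for large $n$.
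\end{proof}

\begin{prop}\label{prop:lower}
If $J(\nu_0)<\infty$, then every neighborhood $U$ of $\nu_0$ satisfies
\[
\liminf_{n\to\infty}\frac1n\log I_n(U)\ge-J(\nu_0).
\]
\end{prop}

\begin{proof}
Write $\nu_0=h\,a_{\nu_0}=\rho\,\sigma$. This measure has no atoms, so $\int e^{\phi_{\nu_0}}da_{\nu_0}<\infty$ by Lemma~\ref{lem:spread}. The inequality $h\phi\le h\log h+e^\phi$ then shows that $\phi_{\nu_0}\in L^1(\nu_0)$. Hence $\log\rho\in L^1(\nu_0)$ as well, and
\[
J(\nu_0)=\int\log\rho\,d\nu_0-\int\phi_{\nu_0}\,d\nu_0+\log A(\nu_0).
\]
Given $\epsilon>0$, choose $M$ with $\int\phi_{\nu_0,M}\,d\nu_0>\int\phi_{\nu_0}\,d\nu_0-\epsilon$. Sample $x_1,\ldots,x_n$ independently from $\nu_0$. Since $k_i\le2\Lambda/n$, the measure $\nu_x$ converges to $\nu_0$ in probability. By Lemma~\ref{lem:spread} and the law of large numbers, with probability tending to one we have $\nu_x\in U$, $A(\nu_x)\le e^\epsilon A(\nu_0)$, and
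\[
\frac1n\sum_i\phi_{\nu_x,M}(x_i)\ge\int\phi_{\nu_0}\,d\nu_0-\epsilon,\qquad\frac1n\sum_i\log\rho(x_i)\le\int\log\rho\,d\nu_0+\epsilon .
\]
On this event, \eqref{eq:split} gives $f(x)\ge e^{-2M}e^{-(J(\nu_0)+3\epsilon)n}\prod_i\rho(x_i)$. Integrate with respect to $\sigma^n$, and let $\epsilon\to0$.
\end{proof}

\section{Proof of the Main Theorems}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:ldp}}
Fix $L>0$, and take $r$ from Theorem~\ref{thm:thin} with $\theta=\theta_0$. Put $\cS=\cS(\theta_0,r/2)$.

\emph{Upper bound.} Let $K\subset\cS$ be compact. Let $E_n\subset\PO$ be such that $\nu_x\in K$ whenever $[x]\in E_n$ and $\nu_x\in\cS$. Cover $K$ by finitely many of the neighborhoods given by Proposition~\ref{prop:upper}. Lemma~\ref{lem:gauge}(1) and Theorem~\ref{thm:thin} then give
\begin{equation}\label{eq:upper}
\limsup_{n\to\infty}\frac1n\log\mu(E_n)\le-\min\Big(L,\ \frac1\Lambda\inf_KJ\Big).
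\end{equation}
For a closed set $F\subset\cA$, the set $K=\{\nu\in\cS:Y_\nu\in F\}$ is compact by Lemma~\ref{lem:spread}(3), and $\inf_KJ\ge\inf_F\cH$. Letting $L\to\infty$ proves the upper bound, with $\mu$ in place of $\PP_n$.

\emph{Lower bound.} Let $O$ be open, and let $Y\in O$ have finite entropy. By Theorem~\ref{thm:resh}, $Y=Y_{\nu_0}$ for some $\nu_0$, and $\nu_0$ has no atoms. By Lemma~\ref{lem:spread}, there are $r'>0$ and a neighborhood $U\subset\cS(\frac18,r')$ of $\nu_0$ on which $Y_\nu\in O$. Lemma~\ref{lem:gauge}(2) and Proposition~\ref{prop:lower} give $\liminf\frac1n\log\mu(X\in O)\ge-\cH(Y)$.

\emph{Normalization.} We have $\cH\ge0$ and $\cH(\mathbb S)=0$. Taking $O=F=\cA$ yields
\begin{equation}\label{eq:total}
\mu(\PO)=e^{o(n)} .
\end{equation}
So both bounds hold for $\PP_n$.

\emph{The rate function.} The set $\{Y_\nu:\nu\in\cS\}$ is compact, and its complement has $\mu$-measure at most $e^{-Ln}$. By the lower bound, $\cH\ge L$ on this complement. So for $t<L$, the set $\{\cH\le t\}$ is the image of $\{\nu\in\cS:J(\nu)\le t\}$. It is compact by Lemma~\ref{lem:spread}(3).

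Suppose finally that $J(\nu)=0$, that is, $\nu=a_\nu$. Then $\nu$ has no atoms, so $e^{\phi_\nu}$ lies in every $L^p$. Moreover
\[
-\Delta_{g_0}\phi_\nu=8\pi\Big(\frac{e^{\phi_\nu}}{A(\nu)}-1\Big).
\]
By elliptic regularity the metric is smooth, and it has constant curvature. Hence $Y_\nu=\mathbb S$, and $\nu$ is a M\"obius image of $\sigma$. \qed

\subsection{Proof of Theorem~\ref{thm:round}}
We prove a stronger statement, which also says that the curvature is equidistributed.

\begin{prop}\label{prop:equi}
Let $U$ be an open neighborhood of $\sigma$ in $\mathcal P$. There is $c>0$ such that, for all large $n$ and with probability at least $1-e^{-cn}$, the surface $X$ has a representative $x$ with $\nu_x\in U$.
\end{prop}

\begin{proof}
Take $L=1$ above. Let $K$ be the set of $\nu\in\cS$ that have no M\"obius image in $U$. This set is compact, and $J$ is lower semicontinuous and positive on it. So $\inf_KJ>0$. Now apply~\eqref{eq:upper} and~\eqref{eq:total}. The constant is uniform in $\kk$, because the sequence $\kk^{(n)}$ was arbitrary.
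\end{proof}

The map $\nu\mapsto Y_\nu$ is continuous near $\sigma$, so Theorem~\ref{thm:round} follows. \qed

\subsection{Proof of Theorem~\ref{thm:dist}}
Now $k_i=2/n$ for all $i$. The density $f$ is symmetric, so $\PP_{\kk}$ is invariant under relabeling. For a bounded continuous function $h$, this gives
\[
\mathbf E\,h(d_X(x_1,x_2))=\mathbf E\iint h(d_X)\,d\nu_x\,d\nu_x+O(1/n).
\]
By Proposition~\ref{prop:equi} and Theorem~\ref{thm:resh}, the right side tends to $\iint h(d_0)\,d\sigma\,d\sigma$. A $d_0$-ball of radius $s$ has area $\sin^2(\sqrt\pi s)$. This proves (1).

For (2), call a pair of singularities \emph{close} if its distance is at most $t/n$.

\begin{lemma}\label{lem:pairs}
Fix an abstract forest with $j$ edges on a set $I$ of $s$ labels. The probability that all its edges are close pairs is $(1+o(1))(\pi t^2/n^2)^j$.
\end{lemma}

\begin{proof}
We may assume that $1,2,n\notin I$. Write $y=(y_i)_{i\in I}$ for the points with labels in $I$, and $x'$ for the others. By M\"obius invariance, the conditional law of $y$, given any representative of $x'$, is proportional to $f(x',y)\,d\sigma^s(y)$.

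By Proposition~\ref{prop:equi} and a diagonal argument, we may discard an event of probability $o(n^{-2j})$ and assume that the empirical measure of $x'$ tends to $\sigma$. Put
\[
\phi'=\frac2n\sum_{i\notin I}G(\cdot,x_i),\qquad\psi=\frac2n\sum_{i\in I}G(\cdot,y_i).
\]
By Lemma~\ref{lem:spread}, $e^{\phi'}\to e^2$ in $L^p(\sigma)$ for every $p<\infty$. Comparison with the truncated potentials gives $\phi'\ge2-o(1)$ everywhere.

Let $A'=\int e^{\phi'}d\sigma$ and $a'=e^{\phi'}\sigma/A'$. The density of $a'$ tends to $1$ in $L^2$, and $\int G(\cdot,y_i)\,d\sigma=1$. Hence, uniformly in $y$,
\[
\frac{A(\nu_x)}{A'}=\int e^\psi\,da'=1+\frac{2s+o(1)}n .
\]
So the conditional density of $y$ is proportional to $(1+o(1))\,w(y)$, where
\[
w(y)=\prod_{i\in I}e^{2\phi'(y_i)-4}\prod_{\{i,l\}\subset I}\|y_i-y_l\|^{-8/n}.
\]

Let $Q$ be the measure $\sigma^s$ conditioned on the event that $d_0(y_i,y_l)\le2t/n$ for every edge $\{i,l\}$. This event has measure $(1+o(1))(4\pi t^2/n^2)^j$. Under $Q$, the root of each component is uniform on $S^2$, and every other point is uniform in a ball of radius $2t/n$ around its parent. The roots may be chosen freely.

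Thus each $y_i$ is uniform, and $\mathbf E_Q\|y_i-y_l\|^{-1}=O(n)$ for $i\ne l$. It follows that each factor of $w$ tends to $1$ in every $L^p(Q)$, so $w\to1$ in $L^1(Q)$. The same argument for the forest without edges gives $\int w\,d\sigma^s\to1$.

It remains to compare distances. Since $e^{\phi'+\psi}/A(\nu_x)\ge1-o(1)$, we have $d_X\ge(1-o(1))\,d_0$. In particular, the event in the lemma is contained in the event defining $Q$.

For the opposite inequality, let $\{i,l\}$ be an edge, and let $\langle\cdot\rangle$ denote the average along the short round arc from $y_i$ to $y_l$. Then
\[
\frac{d_X(y_i,y_l)^2}{d_0(y_i,y_l)^2}\le\frac{\langle e^{\phi'}\rangle\,\langle e^\psi\rangle}{A(\nu_x)} .
\]
Under $Q$, the point at any fixed fraction of the arc is uniform on $S^2$. So $\langle e^{\phi'}\rangle\to e^2$ in probability. For every $z\in S^2$ we have $\langle\|\cdot-z\|^{-1/2}\rangle\le C\,d_0(y_i,y_l)^{-1/2}$. By H\"older's inequality, $1\le\langle e^\psi\rangle\le(C/d_0(y_i,y_l))^{4s/n}$, and this tends to $1$ in probability.

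Therefore $d_X/d_0\to1$ in $Q$-probability on every edge. The event in the lemma thus has $Q$-probability $4^{-j}+o(1)$, and the lemma follows.
\end{proof}

The $m$-th factorial moment of the number of close pairs is a sum over ordered $m$-tuples of distinct pairs. There are $(1+o(1))(n^2/2)^m$ tuples of disjoint pairs. By Lemma~\ref{lem:pairs}, they contribute $(\pi t^2/2)^m+o(1)$.

Any other tuple spans a graph with $v$ vertices and $b$ components, where $v>2b$. Apply the lemma to a spanning forest of this graph, which has $v-b$ edges. The tuples of this shape contribute $O(n^{v-2(v-b)})=o(1)$. So all factorial moments converge to those of the Poisson law of mean $\pi t^2/2$. This proves (2). \qed

\subsection{Examples}
We close with two illustrations of Theorem~\ref{thm:ldp} for equal curvatures.

\begin{Ex}
Let $Y$ be a cylinder of radius $\rho$ closed by two hemispheres, with total area one. Its curvature is uniform on a set of area $4\pi\rho^2$, so $\cH(Y)=-\log(4\pi\rho^2)$. As $\rho\to0$, its diameter is asymptotic to $1/(2\pi\rho)$. Combining this with Proposition~\ref{prop:diam} and~\eqref{eq:total}, we get, for each fixed $D\ge1$ and all large $n$,
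\[
(CD)^{-2n}\le\PP_{\kk}(\diam X\ge D)\le(C/D)^n .
\]
\end{Ex}

\begin{Ex}
Let $Y$ be a cube, or any surface whose curvature is not absolutely continuous with respect to area. Then $\cH(Y)=\infty$. Since $\cH$ is lower semicontinuous, for every $L$ there is a neighborhood of $Y$ whose probability is at most $e^{-Ln}$ for all large $n$.
\end{Ex}

\end{document}
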